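\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathbf O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\sP}{\mathscr P}
\newcommand{\frc}{\mathfrak c}
\newcommand{\frd}{\mathfrak d}
\newcommand{\frf}{\mathfrak f}
\newcommand{\frmm}{\mathfrak m}
\newcommand{\frn}{\mathfrak n}
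\newcommand{\frp}{\mathfrak p}
\newcommand{\frq}{\mathfrak q}
\newcommand{\ol}{\overline}
\newcommand{\one}{\underline{1}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\reg}{reg}

\title{Euler classes, tame twists and optimal integrality of critical values of Hecke $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kings and Sprang proved that the regularized critical Hecke $L$-values of a totally imaginary field, divided by CM periods, are integral away from the conductor, the discriminant and the regularizing ideal. We find the exact bound at ordinary places. For every critical character, the $p$-adic valuations of the values of its tame twists of $p$-power order have as infimum the valuation of an explicit product of local $\varepsilon$-factors. The prime $p$ may be $2$, and it may divide the conductor or the discriminant; only certain wildly ramified primes are excluded. It follows that, away from the discriminant, the theorem of Kings and Sprang is optimal in all weights precisely at the ordinary places. The proof expresses a leading term of the twisted values modulo $p$ through the Euler class of a formal torus.
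\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Integrality of critical values}
Let $L$ be a totally imaginary number field of degree $2d$, with discriminant $d_L$ and different $\frd$, and let $\Sigma$ be a CM type of $L$ lifted from a CM subfield. We call an algebraic Hecke character $\chi$ \emph{critical of type $\Sigma$} if its infinity type is $\beta-\alpha$, where $\alpha\ge\one$ is supported on $\Sigma$ and $\beta\ge0$ on $\ol\Sigma$. Here $\one=\sum_{\sigma\in\Sigma}\sigma$. For a prime $\frc$ not dividing the conductor $\frf$ of $\chi$, put
\[
\cL_\frc(\chi):=\frac{(\alpha-\one)!\,(2\pi i)^{|\beta|}}{\Omega^\alpha\,\Omega^{\vee\beta}}\,
\bigl(\chi(\frc)N\frc-1\bigr)\,L(\chi,0),
\]
with the CM periods recalled in Section \ref{sec:periods}. Kings and Sprang \cite[Theorem 4.10]{KS} showed that this number is algebraic and that, for $\frf\neq(1)$, it is integral once $\frf$, $N\frc$ and $d_L$ are inverted. This extended the work of Katz \cite{Katz78} beyond CM fields. It led to Kufner's proof of Deligne's conjecture for Hecke characters \cite{Kufner} and to $p$-adic $L$-functions at unramified non-ordinary primes \cite{KS2}.

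Their estimate is one-sided. It does not exclude a large common factor in all values of a given infinity type, and it does not say how large the denominators at the inverted primes are. For CM fields, and under hypotheses on $p$ and $\frf$, Hida \cite{Hida04,Hida10} and Hsieh \cite{Hsieh} obtained twists with unit values and computed $\mu$-invariants; see also \cite{He,BHTY}. Those results use CM points and automorphic forms over the maximal totally real subfield. For a general field $L$ we know of no earlier result of this kind.

\subsection*{The main results}
Fix a place $v$ of $\ol\Q$ above $p$, with $v(p)=1$. Let $\Sigma_p$ and $\ol\Sigma_p$ be the sets of primes of $L$ induced by $v$ and the embeddings in $\Sigma$ and $\ol\Sigma$ respectively. The type $\Sigma$ is \emph{ordinary} at $v$ if these sets are disjoint. We put
\[
\varepsilon_\Sigma(\chi):=\prod_{\frp\in\Sigma_p}\varepsilon(\chi_\frp),
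\]
where $\varepsilon(\chi_\frp)$ is Tate's local constant at $s=0$. We use the following condition.
\begin{equation*}\tag{T}
\text{Each of $\Sigma_p$ and $\ol\Sigma_p$ contains a prime of ramification index prime to $p$.}
\end{equation*}
For ordinary $\Sigma$ it holds unless $p$ divides both $d_L$ and $d$.

\begin{theorem*}[Optimal integrality, see Theorems \ref{thm:lower} and \ref{thm:main}]
Let $\Sigma$ be ordinary at $v$ and let $\chi$ be critical of type $\Sigma$, of any conductor $\frf$.
\begin{enumerate}
\item If $\frf$ has a prime factor outside $\Sigma_p$, then $v(\cL_\frc(\chi))\ge v(\varepsilon_\Sigma(\chi))$ for all primes $\frc\nmid p\frf$.
\item Assume \textup{(T)}. There is a constant $C_\chi$ such that for every large $n$ there are infinitely many characters $\psi$ with $\psi^{p^n}=1$, of non-trivial conductor prime to $p\frf$, which satisfy
\[
v(\cL_\frc(\chi\psi))\le v(\varepsilon_\Sigma(\chi))+C_\chi\,p^{-n}
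\]
for a suitable prime $\frc\nmid p$.
\end{enumerate}
Hence, under \textup{(T)},
\[
\inf_{\psi,\frc}\ v\bigl(\cL_\frc(\chi\psi)\bigr)=v\bigl(\varepsilon_\Sigma(\chi)\bigr),
\]
where $\psi$ runs over the characters of finite order and non-trivial conductor prime to $p\frf$, and $\frc\nmid p$.
\end{theorem*}

If $\frf$ is prime to $p$, the right hand side is
\[
-\sum_{\sigma\in\Sigma}\bigl(\alpha_\sigma-\tfrac12\bigr)\,v(\sigma(\frd)).
\]
This is the exact denominator that replaces the inversion of $d_L$. For $p\nmid d_LN\frf$, part (1) is \cite[Theorem 4.10]{KS}. For $p\nmid d_L$ it is close to \cite[Theorem 5.27]{KS}, and an integrality estimate for Eisenstein--Kronecker classes at ramified primes also appears in work of Liu \cite{Liu}. The main point is therefore part (2).

\begin{corollary*}[see Corollary \ref{cor:dichotomy}]
Let $p\nmid d_L$. The bound $v(\cL_\frc(\chi))\ge0$ of Kings and Sprang is optimal for every critical infinity type attached to $\Sigma$ if and only if $\Sigma$ is ordinary at $v$. In that case it is attained, for each infinity type, by a regularized partial $L$-value.
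\end{corollary*}

No non-vanishing of $L(\chi,0)$ is assumed. So part (2) also shows that a central value $L(\chi\psi,0)$ is non-zero for infinitely many $\psi$ of bounded $p$-power order. For elliptic curves over $\Q$, the analogous upper bound on valuations was deduced by Kriz and Nordentoft \cite{KN} from a conjecture of Kurihara \cite{Kurihara}, which is tied to the Iwasawa main conjecture. Our proof uses no main conjecture.

Three questions are left open. We do not show that the infimum is attained by a complete $L$-value, and we prove nothing about the classical $\mu$-invariant at a fixed tame level. At non-ordinary places we show that the bound of \cite{KS} can be improved, but we do not find the optimal one. Finally, we do not know whether (T) is necessary.

\subsection*{Overview of the method}
Let $\cA$ be an abelian scheme with CM by $O_L$. The Eisenstein--Kronecker class of \cite{KS} is equivariant for the units of $L$. On a tower of \'etale covers of $\cA$ we make it equivariant for the $S$-units. It then fails to extend across the origin, and the obstruction is a local Euler class attached to the formal group of $\cA$. This follows the topological view of Eisenstein classes as transgressions of an Euler class, developed in \cite{BCG}.

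For a character congruent to $1$, the obstruction determines the leading term modulo $p$ of the twisted $L$-values as a regulator. The result is an analogue of the refined class number formula of Gross \cite{Gross}, which Hirose \cite{Hirose} proved by means of Shintani's method. Our calculation uses the local cocycles of Spie{\ss} \cite{Spiess} and Dasgupta--Spie{\ss} \cite{DS}.

Two things must then be shown to be non-zero. For the Euler class, a weight filtration reduces this to one coefficient of an explicit determinant. For the regulator we add auxiliary primes, in the spirit of Kolyvagin's method \cite{MR}, three at a time. A general $\chi$ becomes congruent to $1$ over an abelian extension $F/L$. The $L$-value over $F$ is a product of integral values over $L$, so each factor has small valuation if the product does. The field $F$ is in general ramified at $p$, and we therefore need part (1) at ramified primes even when $p\nmid d_L$.

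\subsection*{Outline of the paper}
Section 1 fixes notation and periods. Section 2 constructs the class for the $S$-units and proves the lower bound. The Euler class is computed in Section 3 and the leading term in Section 4. Section 5 chooses the auxiliary primes, and Section 6 completes the proofs.

\section{Ordinary CM types}

In this section we fix our conventions. Until Section \ref{sec:nonord} the type $\Sigma$ is ordinary at $v$.

\subsection{Hecke characters}
We identify $\C$ with $\C_p$ by an isomorphism inducing $v$. Let $\OO$ be the valuation ring of $\C_p$, with maximal ideal $\frmm$ and residue field $k=\ol\F_p$. We write $a\sim b$ if $v(a)=v(b)$. For a finite set $S$ of primes put $L_S=\prod_{w\in S}L_w$ and $O_S=\prod_{w\in S}O_w$. For $S=\Sigma_p$ and $S=\ol\Sigma_p$ we use the subscripts $\Sigma$ and $\ol\Sigma$. Put $U=O_\Sigma^\times$ and fix a generator $D$ of $\frd O_\Sigma$. We write $x^\alpha=\prod_\sigma\sigma(x)^{\alpha_\sigma}$, and similarly $x^\beta$. For an adele $x$ these depend only on its components at $\Sigma_p$ and at $\ol\Sigma_p$ respectively.

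We view $\chi=\prod_w\chi_w$ as a character of the finite ideles with open kernel. It satisfies $\chi(\lambda)=\lambda^{\beta-\alpha}$ for $\lambda\in L^\times$, and an unramified $\chi_w$ takes the value $\chi(w)$ on uniformizers. The character $\widehat\chi(x)=\chi(x)x^{\alpha-\beta}$ is trivial on $L^\times$, so it has values in $\OO^\times$. Each critical infinity type belongs to some character unramified at $p$. Indeed, $u^{\beta-\alpha}$ is a root of unity for $u\in O_L^\times$, and it equals $1$ if $u\equiv1$ modulo an odd prime number.

Let $\mathbf e\colon\Q_p/\Z_p\to\C^\times$ be given by $\exp(2\pi ix)$ on $\Z[1/p]$. The constants $\varepsilon(\chi_\frp)$ are formed with $\mathbf e\circ\mathrm{Tr}$ and the self-dual measure \cite[\S3]{Tate}. If $\chi_\frp$ is unramified, then $\varepsilon(\chi_\frp)=\chi_\frp(D)N\frd_\frp^{1/2}$. As $\widehat\chi$ has unit values, every $\chi$ satisfies
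\begin{equation}\label{eq:nu}
v\Bigl(\prod_{\frp\in\Sigma_p}\chi_\frp(D)N\frd_\frp^{1/2}\Bigr)=-\nu(\alpha),
\qquad \nu(\alpha):=\sum_{\sigma\in\Sigma}\bigl(\alpha_\sigma-\tfrac12\bigr)v(\sigma(\frd)).
\end{equation}
For the same reason $\chi(w)\in\OO$ for $w\notin\Sigma_p$, $w\nmid\frf$, and
\[
\cE(\chi):=\prod_{\frp\in\Sigma_p,\ \frp\nmid\frf}\bigl(1-\chi(\frp)^{-1}N\frp^{-1}\bigr)\in\OO.
\]
We write $\cL_{\frc,S}(\chi)$ for $\cL_\frc(\chi)$ with the Euler factors at $S$ removed.

\subsection{The formal group and the periods}\label{sec:periods}
Let $R\subset\OO$ be a discrete valuation ring, finite over $W(k)$ and containing the conjugates of $O_L$, over which $\C^\Sigma/O_L$ extends to an abelian scheme $\cA$ with $O_L$-action. The group $\cA[w^\infty]$ is of multiplicative type for $w\in\Sigma_p$ and constant for all other $w$. Hence the formal group $\widehat\cA$ is a formal torus with torsion points $L_\Sigma/O_\Sigma$. Its characters are the $q^t$, $t\in O_\Sigma$, where
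\[
q^t(z)=\mathbf e(\mathrm{Tr}(tz/D))\qquad(z\in L_\Sigma/O_\Sigma).
\]
Its ring of functions is thus the ring $R[[O_\Sigma]]$ of measures on $O_\Sigma$. This description and Cartier duality give
\[
\Lie\cA=O_\Sigma\otimes_{\Z_p}R,\qquad \omega_{\cA^\vee}=O_{\ol\Sigma}\otimes_{\Z_p}R.
\]
Over $\C_p$ the idempotents form bases $(e^p_\sigma)$ and $(e^p_{\ol\sigma})$ of these modules, and $e^p_\sigma q^t=\sigma(t/D)q^t$. For a $\Z_p$-basis $(t_i)$ of $O_\Sigma$, the form $\omega=\bigwedge_i d\log q^{t_i}$ generates $\Omega^d_{\cA/R}$. Its value on $\bigwedge_\sigma e^p_\sigma$ is $\Delta=\det(\sigma(t_i/D))$, and
\begin{equation}\label{eq:Delta}
v(D^{\alpha-\one}\Delta^{-1})=\nu(\alpha).
\end{equation}

The Hodge decomposition $L\otimes\C=\Lie\cA_\C\oplus\omega_{\cA^\vee_\C}$ gives a second pair of bases $(e_\sigma)$, $(e_{\ol\sigma})$. We choose $\ol\Q$-rational eigenvectors and define the periods by
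\begin{equation}\label{eq:periods}
\partial_\sigma=\Omega_\sigma^{-1}e_\sigma=\Omega_{p,\sigma}^{-1}e^p_\sigma,\qquad
\omega_{\ol\sigma}=(2\pi i)^{-1}\Omega^\vee_{\ol\sigma}\,e_{\ol\sigma}=\Omega^\vee_{p,\ol\sigma}\,e^p_{\ol\sigma}.
\end{equation}
We scale the eigenvectors so that all $\Omega_{p,\sigma}$ and $\Omega^\vee_{p,\ol\sigma}$ are units. For $p\nmid d_L$ this says that they are integral bases at $v$, and $\Omega,\Omega^\vee$ are then the periods of \cite[\S4.2]{KS}. For a finite extension $F/L$ we use $O_F\otimes_{O_L}\cA$. The periods at an embedding of $F$ are then those at its restriction to $L$.

\section{An Eisenstein--Kronecker class for the $S$-units}

In this section we construct the class, determine its boundary and relate it to $L$-values. All complexes $R\Gamma$ are computed with Godement resolutions, so that groups of automorphisms act on them.

\subsection{The Euler class}
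Put $\cN=R[[O_\Sigma]]\,\omega$. Its local cohomology along the zero section of $\Spec R[[O_\Sigma]]$ is a module $\cH$ placed in degree $d$. If $\mathcal K$ denotes the cohomology complex of $\cN$ on the complement of the zero section, there is a $U$-equivariant triangle
\begin{equation}\label{eq:local}
\cH[-d]\to\cN\to\mathcal K .
\end{equation}
The fundamental class $\delta\in\cH$ of the zero section is $U$-invariant. Composing it with the first arrow gives the \emph{Euler class} $\eu\in H^d(U,\cN)$, where $U$ is regarded as a discrete group.

\subsection{Construction of the class}
Let $S$ be a finite set of primes which contains $\ol\Sigma_p$, is disjoint from $\Sigma_p$, and generates the class group. Let $E$ be the group of $S$-units and let $\frc\notin S\cup\Sigma_p$ be a prime. Put
\[
X=\varprojlim_{\frn}\ \frn\otimes_{O_L}\cA,
\]
where $\frn$ runs over the integral ideals supported on $S$. The transition maps are finite \'etale, and $E$ acts on the group scheme $X$ by automorphisms. The \'etale torsion points give $E$-equivariant embeddings of $L_S$ and of $C:=\cA[\frc]$ into $X(R)$. All levels of the tower have the same formal group, so there is also an $E$-equivariant morphism $\Spec R[[O_\Sigma]]\to X$.

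For an $R[C]$-module, a superscript $0$ denotes the image of the idempotent $1-N\frc^{-1}\sum_{c\in C}[c]$. In particular $R[C]^0$ is the module of functions on $C$ with sum zero. We write $C_c$ for locally constant functions of compact support. Let $\partial$ be the connecting morphism of
\[
0\to C_c(L_S\smallsetminus0,R)\otimes R[C]^0\to C_c(L_S,R)\otimes R[C]^0\to R[C]^0\to0 .
\]

\begin{proposition}\label{prop:Eis}
In the derived category of $R[E]$-modules there is a morphism
\[
\Eis\colon C_c(L_S\smallsetminus0,R)\otimes R[C]^0\to\cN[d-1]
\]
such that $\Eis\circ\partial=\pm\,\eu\circ\mathrm{ev}_0$, where $\mathrm{ev}_0(h)=h(0)$.
\end{proposition}

\begin{proof}
Let $Z\subset L_S$ be compact open. Then $Z+C\subset X$ is the preimage of finitely many disjoint sections at some finite level. Cohomology commutes with the limit defining $X$. So the cohomology of $\Omega^d$ with supports in $Z+C$ is $C_c(Z\times C,R)\otimes\cH$, placed in degree $d$.

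Translations act trivially on the cohomology of $\Omega^d$ on an abelian scheme, whence $R\Gamma(X,\Omega^d)^0=0$. The residue map is therefore a quasi-isomorphism
\begin{equation}\label{eq:residue}
R\Gamma\bigl(X\smallsetminus(Z+C),\Omega^d\bigr)^0\simeq C_c(Z,R)\otimes R[C]^0\otimes\cH\,[1-d].
\end{equation}
Let $\mathcal C$ be the direct limit of the left hand side over all $Z$, and $\mathcal C'$ the limit over those $Z$ not containing $0$. Restriction to $\Spec R[[O_\Sigma]]$ maps the arrow $\mathcal C'\to\mathcal C$ to the arrow $\cN\to\mathcal K$ of \eqref{eq:local}. The induced map on mapping fibres is the residue at the origin,
\[
\mathrm{ev}_0\otimes\mathrm{id}\colon R[C]^0\otimes\cH[-d]\to\cH[-d].
\]
We define $\Eis$ by tensoring with $\delta$, inverting \eqref{eq:residue}, and applying $\mathcal C'\to\cN$. The formula follows from the morphism of triangles just described.
\end{proof}

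\subsection{Test functions}
Consider compactly supported functions $f(t,y,c)$ on $O_\Sigma\times(L_S\smallsetminus0)\times C$ with $\sum_cf(t,y,c)=0$. Let $u\in E$ act by
\[
(uf)(t,y,c)=u^{\one}f(ut,u^{-1}y,u^{-1}c).
\]
By integration in $t$, the morphism $\Eis$ maps the module of locally constant $R$-valued functions of this kind to $R[d-1]$. This module is flat, so we may extend scalars to any $R$-algebra.

Fix an orientation of $O_L^\times\otimes\mathbb R$. Each torsion-free $\Gamma\subset O_L^\times$ of finite index then has a fundamental class $[\Gamma]\in H_{d-1}(\Gamma,\Z)$. For $\Gamma$-invariant $f$ put
\[
\langle f\rangle_\Gamma:=\Eis(f)\cap[\Gamma].
\]
By reducing modulo $p^m$ and passing to the limit, we extend this to continuous $f$ with values in $\OO$, and then in $\C_p$. We have $\langle uf\rangle_\Gamma=\langle f\rangle_\Gamma$ for $u\in E$, and $\langle f\rangle_{\Gamma'}=[\Gamma:\Gamma']\langle f\rangle_\Gamma$ for $\Gamma'\subset\Gamma$. We call a continuous $O_L^\times$-invariant $f$ a \emph{test function} and put
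\[
I(f):=[O_L^\times:\Gamma]^{-1}\langle f\rangle_\Gamma .
\]

\begin{lemma}\label{lem:integral}
If a test function $f$ has values in $\OO$ (resp.\ in $\frmm$), then $I(f)$ lies in $\OO$ (resp.\ in $\frmm$).
\end{lemma}

\begin{proof}
For small $\frn$, each coset $Y$ of $\frn O_S$ which meets the support of $f$ has torsion-free stabilizer $\Gamma_Y\subset O_L^\times$. Then $I(f)=\sum_Y\langle f1_Y\rangle_{\Gamma_Y}$, the sum being over representatives of the orbits. This proves the first claim. The second follows by scaling, since the support is compact.
\end{proof}

\subsection{Comparison with Eisenstein series}
We recall what we need from \cite{KS}. Let $\cB=\frn\otimes\cA$. Let $\sP^{(b)}$ be the restriction of the Poincar\'e bundle to the $b$-th infinitesimal neighbourhood of $\cB\times0$, viewed as a sheaf on $\cB$. Each non-zero $a\in O_L$ induces a map $[a]_\#\colon\sP^{(b)}\to[a]^*\sP^{(b)}$, which is invertible over $\C$, and over $R$ if $a$ is prime to $p$. These maps define an action of translations by torsion points and, over $\C$, a canonical section $\mathbf 1$ at each torsion point \cite[Theorem 2.8, Corollary 2.9]{KS}.

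Let $h_0=N\frc\cdot1_{\{0\}}-1_C$, and let $\Gamma$ fix $C$ pointwise. The Eisenstein--Kronecker class is the unique element of
\[
\varprojlim_bH^{d-1}(\cB_\C\smallsetminus C,\Gamma;\sP^{(b)}\otimes\Omega^d)
\]
with residue $h_0\cdot\mathbf 1$ \cite[Theorem 2.20]{KS}. Let $z\ne0$ be a point killed by an ideal prime to $\frc$. Suppose that $\Gamma$ fixes $z$ and that $\beta-\alpha$ is trivial on $\Gamma$. Apply to the class the derivative $\nabla^{\alpha-\one}$, the $\beta$-component of the moment map at $z$, and the cap product with $[\Gamma]$. By \cite[Theorem 3.27]{KS} the result, in the bases $e_\sigma,e_{\ol\sigma}$, is
\begin{equation}\label{eq:KS}
\pm(\alpha-\one)!\sum_{c\in C}h_0(c)\sum_{\lambda\in(z+c+\frn)/\Gamma}\lambda^{\beta-\alpha}N\lambda^{-s}\Big|_{s=0}.
\end{equation}

We next describe $\sP^{(b)}$ on the tower. Put $\mathsf T=\frn O_{\ol\Sigma}$. By Cartier duality the ring of functions on $\widehat\cB^\vee$ is $R[[\mathsf T]]$. Let $R_b$ be its quotient by the $(b+1)$-st power of the augmentation ideal. For $y\in L_S$ put
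\[
[y]=\sum_{|\beta|\le b}y^\beta\,(e^p)^\beta/\beta!\ \in R_b[1/p].
\]
For $y\in\mathsf T$ this is the image of the group element $y$.

Let $\cB'\to\cB$ be the \'etale isogeny with kernel $\mathsf T/p^j\mathsf T$. Its dual has kernel $\Spec R[\mathsf T/p^j\mathsf T]$. Over this kernel the Poincar\'e bundle acquires a unique rigidified trivialization on $\cB'$, and the descent datum is the Weil pairing. Now $R_b/p^m$ is a quotient of $R[\mathsf T/p^j\mathsf T]$ for large $j$. With the appropriate sign in Cartier duality, the sections of $\sP^{(b)}/p^m$ are thus the $R_b$-valued functions $g$ on $X\otimes R/p^m$ such that
\begin{equation}\label{eq:triv}
g(x+y)=[y]\,g(x)\qquad(y\in\frn O_S).
\end{equation}
By uniqueness this description is compatible with all $[a]_\#$. Restricting to $\widehat\cA\subset X$ and letting $m$ grow, we obtain a trivialization of $\sP^{(b)}$ over $R[[O_\Sigma]]$. Compare \cite[\S5.2]{KS}, where $p\nmid d_L$.

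\begin{lemma}\label{lem:triv}
\begin{enumerate}
\item At the image in $\cB$ of $y_0\in L_S$, the section $\mathbf 1$ is the function $y\mapsto[y]$ on $y_0+\frn O_S$.
\item At a torsion point $z$ of $\widehat\cA$, the derivatives and moments used in \eqref{eq:KS} are the invariant derivatives in the above trivialization.
\end{enumerate}
\end{lemma}

\begin{proof}
Applying $[a]_\#$ for an integer $a$ which kills the point, we reduce both claims to the origin. There (1) is clear.

The operations in \eqref{eq:KS} are the invariant derivatives in a second trivialization of the Poincar\'e bundle, over the formal neighbourhood of the origin in $\cB_\C\times\cB^\vee_\C$. It is the horizontal trivialization on the universal vector extension, restricted along the CM splitting of the Hodge filtration, and it is also compatible with all $[a]_\#$. The quotient of the two trivializations is thus a power series $u$ with $u(0,0)=1$ and $u(ax,x')=u(x,a^\vee x')$. In logarithmic coordinates $a$ acts on $x$ through $\Sigma$ and on $x'$ through $\ol\Sigma$. Comparing coefficients gives $u=1$.
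\end{proof}

Write a locally constant function on $O_\Sigma$ as $\rho(t)=\sum_z\widehat\rho(z)q^t(z)$ with $z\in L_\Sigma/O_\Sigma$, and view $h_0$ as a function on $L_\frc$ supported on $\frc^{-1}O_\frc$.

\begin{proposition}\label{prop:interpolation}
Let $\rho$ be locally constant, let $\phi\in C_c(L_S\smallsetminus0,\C_p)$, and let $\beta-\alpha$ be a critical infinity type. Suppose that $f=\rho(t)t^{\alpha-\one}\phi(y)y^\beta h_0(c)$ is a test function. Let $\Phi$ be the function on the finite adeles with components $\widehat\rho$ at $\Sigma_p$, $\phi(-y)$ at $S$, $h_0$ at $\frc$, and $1_{O_w}$ elsewhere. Then
\[
I(f)=c_{\alpha,\beta}\,\frac{(\alpha-\one)!\,(2\pi i)^{|\beta|}}{\Omega^\alpha\Omega^{\vee\beta}}
\sum_{\lambda\in L^\times/O_L^\times}\Phi(\lambda)\lambda^{\beta-\alpha}N\lambda^{-s}\Big|_{s=0},
\]
where $c_{\alpha,\beta}=\pm\Omega_p^\alpha\Omega_p^{\vee\beta}D^{\alpha-\one}\Delta^{-1}$ is independent of $\rho$ and $\phi$ and has valuation $\nu(\alpha)$.
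\end{proposition}

\begin{proof}
It suffices to prove the corresponding formula for $\langle f\rangle_\Gamma$, with the sum over $L^\times/\Gamma$. By linearity we may take $\rho(t)=q^t(z)$ and let $\phi$ be the characteristic function of a coset $y_0+\frn O_S\not\ni0$. Let $x\in\cB(R)$ be the image of $y_0$. We shrink $\Gamma$ so that it fixes $x$, $z$ and the points of $C$, and so that $\beta-\alpha$ is trivial on it.

Choose $N$ such that $p^N\mathbf 1$ is an integral section of $\sP^{(b)}$ along $x+C$. The sheaf $\sP^{(b)}$ is an iterated extension of constant bundles, so $R\Gamma(\cB,\sP^{(b)}\otimes\Omega^d)^0=0$. Hence there is a unique class
\[
\kappa_b\in H^{d-1}\bigl(\cB\smallsetminus(x+C),\Gamma;\sP^{(b)}\otimes\Omega^d\bigr)^0
\]
with residue $p^Nh_0\cdot\mathbf 1$. By Lemma \ref{lem:triv}(1), its pull-back to $X\otimes R/p^m$ has residue $p^N\phi(y)[y]h_0\otimes\delta$. By \eqref{eq:residue}, its restriction to $\widehat\cA$ is congruent to $\Eis(p^N\phi(y)[y]h_0)$ modulo $p^m$, for every $m$. Consequently $p^N\langle f\rangle_\Gamma$ is obtained from this restriction by integrating $q^t(z)t^{\alpha-\one}$, taking the $\beta$-th moment, and capping with $[\Gamma]$. Here the integration amounts to applying $D^{\alpha-\one}(e^p)^{\alpha-\one}$ at $z$ to the coefficient of $\omega$.

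Over $\C$ the classes $p^{-N}\kappa_b$ are compatible as $b$ varies, and they have the residue of the translate by $x$ of the Eisenstein--Kronecker class. So they are equal to it. The formula now follows from Lemma \ref{lem:triv}(2), from \eqref{eq:KS} at the point $z-x$, and from \eqref{eq:periods}. The valuation of $c_{\alpha,\beta}$ is given by \eqref{eq:Delta}.
\end{proof}

\subsection{The lower bound}\label{sec:lower}
Let $\chi$ be critical of type $\Sigma$. Let $S_1\subset S$ be a non-empty set such that $\chi$ is unramified outside $S_1\cup\Sigma_p$. Choose $x_i\in L_S^\times$ representing the ideal classes and put
\[
\phi_0=\prod_{w\in S_1}\chi_w^{-1}1_{O_w^\times}\prod_{w\in S\smallsetminus S_1}1_{O_w},
\qquad \phi(y)=\sum_i\chi(x_i)\phi_0(x_iy).
\]
For $\frp\in\Sigma_p$ put $\rho^*_\frp=\chi_\frp1_{O_\frp^\times}$. Let $\rho_\frp=\rho_\frp^*$ if $\chi_\frp$ is ramified and $\rho_\frp=1_{O_\frp}$ otherwise. With $\rho=\prod\rho_\frp$ and $\rho^*=\prod\rho^*_\frp$ we obtain test functions
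\[
f_\chi=\rho(t)t^{\alpha-\one}\phi(y)y^\beta h_0,\qquad
f^*_\chi=\rho^*(t)t^{\alpha-\one}\phi(y)y^\beta h_0 .
\]
They have values in $\OO$, because $\chi(x_i)y^\beta=\widehat\chi(x_i)(x_iy)^\beta$. If $S_1=S$, then
\begin{equation}\label{eq:fstar}
\phi(y)y^\beta=\widehat\chi(y)^{-1}1_\cD(y),\qquad
\rho^*(t)t^{\alpha-\one}=\widehat\chi(t)\,t^{-\one}1_U(t),
\end{equation}
where $\cD=\bigcup_ix_i^{-1}O_S^\times$. Note that $\cD/O_S^\times$ is a fundamental domain for $E/O_L^\times$ in $L_S^\times/O_S^\times$.

\begin{theorem}\label{thm:lower}
One has
\[
I(f_\chi)\sim\cL_{\frc,S_1}(\chi)/\varepsilon_\Sigma(\chi),\qquad I(f^*_\chi)=\cE(\chi)\,I(f_\chi).
\]
In particular $v(\cL_{\frc,S_1}(\chi))\ge v(\varepsilon_\Sigma(\chi))$.
\end{theorem}

\begin{proof}
Up to a sign which is the same in both cases, the sum in Proposition \ref{prop:interpolation} is the value at $s=0$ of Tate's zeta integral over the finite ideles, with $\phi_0$ in place of $\phi$. The local integral is $1$ at $w\in S_1$. At $\frc$ it is the Euler factor times $N\frc-\chi(\frc)^{-1}$. At the other primes outside $\Sigma_p$ it is the Euler factor.

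At $\frp\in\Sigma_p$ the local functional equation shows that $\widehat{\rho^*_\frp}$ contributes
\[
\chi_\frp(D)N\frd_\frp^{1/2}\,\varepsilon(\chi_\frp)^{-1}\,L(\chi_\frp,0)/L(\chi_\frp^{-1},1),
\]
and that $\widehat{\rho_\frp}$ contributes the same without the denominator. Both formulas now follow from \eqref{eq:nu}. The inequality follows from Lemma \ref{lem:integral}.
\end{proof}

Taking for $S_1$ the prime factors of $\frf$ outside $\Sigma_p$, we obtain part (1) of the theorem in the introduction.

\section{Explicit computation of the Euler class}

In this section we assume that $\mu_p\subset L$, and we compute the Euler class modulo $p$.

The ramification index of $\frp\in\Sigma_p$ is $(p-1)m_\frp$ for an integer $m_\frp$. In particular $u^{\one}\equiv1\pmod p$ for $u\in U$. Let $\ol U$ be the quotient of $U/U^p$ by the image of $\prod_\frp(1+\frp^{pm_\frp}O_\frp)$. We use the following standard facts \cite{FV}. The image of $1+\frp^{pm_\frp}O_\frp$ has order $p$ and consists of the unramified Kummer classes at $\frp$. The space $\ol U$ has dimension $d$. Its $\frp$-component has the basis
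\begin{equation}\label{eq:basis}
1+c_r\varpi^j\qquad(0<j<pm_\frp,\ p\nmid j),
\end{equation}
where $\varpi$ is a uniformizer and the $c_r$ lift a basis of the residue field.

The total mass is a $U$-invariant map $\cN\to k$. Let $\ol{\eu}\in H^d(U,k)$ be the image of $\eu$. Through $\bigwedge^dU\to H_d(U,\Z)$ it defines an alternating $d$-form on $U$.

\begin{theorem}\label{thm:euler}
This form is the pull-back of a non-zero alternating $d$-form on $\ol U$.
\end{theorem}

\begin{proof}
By the K\"unneth formula for local cohomology, $\ol\eu$ is up to sign the cup product of the classes attached to the individual primes of $\Sigma_p$. So we may assume that $O=O_\Sigma$ is a discrete valuation ring, with ramification index $(p-1)m$ and residue field $\F$ of degree $f$. We let $U$ act on $\Lambda=k[[O]]$ by $q^t\mapsto q^{ut}$; the inverse action changes the form only by a sign.

\smallskip
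\noindent\emph{Step 1: a weight filtration.}
For $0\le i<pm$ and $1\le r\le f$, we denote $q^{c_r\varpi^i}-1$ by $x_{i,r}$ if $i<m$ and by $z_{i,r}$ if $i\ge m$. The $d$ elements $z_{i,r}$ are coordinates on $k[[\varpi^mO]]$. Over this ring $\Lambda$ is free on the monomials in $x$ with exponents less than $p$. Give $x_{i,r}$ the weight $i+\frac12$ and $z_{i,r}$ the weight $i+\frac14$. The weight of a series is the least weight of its monomials. Let $z_i\colon\F\to\Lambda$ be the linear map with $z_i(c_r)=z_{i,r}$ if $m\le i<pm$, and put $z_i=0$ for other $i$. We claim that for all $c\in O$ and $i\ge0$
\begin{equation}\label{eq:weight}
q^{c\varpi^i}-1=z_i(c\bmod\varpi)+\bigl(\text{terms of weight}>i+\tfrac14\bigr).
\end{equation}

For $i\ge m$, write $c\varpi^i=\sum n_{j,r}c_r\varpi^j$ with $m\le j<pm$ and $n_{j,r}\in\Z_p$. Each summand lies in $\varpi^iO$. If $n_{j,r}$ has valuation $a\ge1$, then $(1+z_{j,r})^{n_{j,r}}-1$ has weight
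\[
p^a\bigl(j+\tfrac14\bigr)>j+a(p-1)m+\tfrac14\ge i+\tfrac14 .
\]
This gives \eqref{eq:weight} for $i\ge m$. In particular, for $i<m$ the element $x_{i,r}^p=q^{pc_r\varpi^i}-1$ has weight at least $i+(p-1)m+\frac14>p(i+\frac12)$. So the filtration is multiplicative, with graded ring $k[x]/(x^p)\otimes k[z]$. Expanding $c\varpi^i$ in digits now gives \eqref{eq:weight} for $i<m$ as well.

Let $\gamma=1+c\varpi^j$ with $j\ge1$. We have $(\gamma-1)q^t=q^t(q^{c\varpi^jt}-1)$. By \eqref{eq:weight}, the operator $\gamma-1$ raises weights by at least $j-\frac14$. In this degree it induces the $k[z]$-linear derivation
\begin{equation}\label{eq:symbol}
\sum_{i<m}\sum_r z_{i+j}(cc_r)\,\frac{\partial}{\partial x_{i,r}}
\end{equation}
of the graded ring.

\smallskip
\noindent\emph{Step 2: a formula for the form.}
For a set $J$ of variables $z_{i,r}$, let $\Lambda_J$ be the completion of $\Lambda[J^{-1}]$ for the weight filtration. The principal units multiply each $z_{i,r}$ by $1$ plus terms of positive weight. So they act on $\Lambda_J$, and the last assertion of Step 1 remains true there. The completed \v Cech complex
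\begin{equation}\label{eq:cech}
0\to\Lambda\to\bigoplus_{|J|=1}\Lambda_J\to\cdots\to\bigoplus_{|J|=d}\Lambda_J\to\cH\otimes k\to0
\end{equation}
is exact monomial by monomial. Here $\cH\otimes k$ is spanned by the monomials in which every $z_{i,r}$ has a negative exponent. Since $\Lambda_J$ has no local cohomology for $J\neq\emptyset$, the sequence \eqref{eq:cech} represents the first arrow of \eqref{eq:local} over $k$, equivariantly for the principal units.

Choosing a contraction for each monomial in $z$ gives a $k$-linear contracting homotopy $\mathbf h$ of \eqref{eq:cech}. It preserves weights and commutes with the $\partial/\partial x_{i,r}$. The class $\delta$ generates the socle of $\cH\otimes k$. Up to a non-zero scalar it is therefore represented by
\[
\widetilde\delta=\prod x_{i,r}^{p-1}\Big/\prod z_{i,r}.
\]
We compute the iterated connecting homomorphism of \eqref{eq:cech} with Koszul complexes. The value of our form at principal units $\gamma_1,\dots,\gamma_d$ is then, up to a non-zero scalar, the constant term of
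\begin{equation}\label{eq:zigzag}
\sum_{\pi\in\mathfrak S_d}\mathrm{sgn}(\pi)\;\mathbf h(\gamma_{\pi(d)}-1)\cdots\mathbf h(\gamma_{\pi(1)}-1)\,\widetilde\delta .
\end{equation}
The weight of $\widetilde\delta$ is $-W$, where
\[
W=f\sum_{m\le i<pm}\bigl(i+\tfrac14\bigr)-(p-1)f\sum_{i<m}\bigl(i+\tfrac12\bigr)
=f\sum_{0<j<pm,\ p\nmid j}\bigl(j-\tfrac14\bigr).
\]
If the $\gamma_i$ are the elements \eqref{eq:basis}, the lower bounds of Step 1 for the increases in weight add up to exactly $W$. If one of them is replaced by an element of $1+\varpi^{pm}O$, they add up to more than $W$, and the constant term vanishes. Hence the form factors through $\ol U$.

\smallskip
\noindent\emph{Step 3: a determinant.}
Let the $\gamma_i$ be the elements \eqref{eq:basis}. By Step 2 we may replace each $\gamma_i-1$ in \eqref{eq:zigzag} by its symbol \eqref{eq:symbol}. The symbols are linear forms in $z$, whose coefficients form a $d\times d$ matrix $M$ over the commutative ring $k[\partial/\partial x]$.

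The expression \eqref{eq:zigzag} is alternating and multilinear over this ring. So it equals $\det(M)\prod x_{i,r}^{p-1}$ times the analogous expression for the operators $z_{i,r}$ acting on $1/\prod z_{i,r}$. The latter is a non-zero constant, because the Koszul complex of the $z_{i,r}$ on $k[z][J^{-1}]$ is acyclic for $J\ne\emptyset$. It remains to show that $\det(M)\prod x_{i,r}^{p-1}\ne0$.

For $\tau\colon\F\to k$ put $a_i^\tau=\sum_r\tau(c_r)\,\partial/\partial x_{i,r}$ if $0\le i<m$, and $a^\tau_i=0$ otherwise. Diagonalizing multiplication in $\F\otimes k$ gives
\[
\det M=\pm\prod_\tau\det(a^\tau_{i-j})_{i,j},\qquad m\le i<pm,\quad 0<j<pm,\ p\nmid j.
\]
The $a_i^\tau$ with $0\le i<m$ form a basis of the span of the $\partial/\partial x_{i,r}$, and their $p$-th powers act as zero. The only monomial of degree $d$ in them which survives is $\prod(a_i^\tau)^{p-1}$. It acts as a non-zero multiple of $\prod(\partial/\partial x_{i,r})^{p-1}$, so it does not kill $\prod x_{i,r}^{p-1}$.

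We therefore need the coefficient of $(a_0\cdots a_{m-1})^{p-1}$ in $\det(a_{i-j})$. The increasing bijection $j\mapsto i(j)$ has $i(j)-j=m-1-\lfloor j/p\rfloor$, so it contributes this monomial. It is the unique bijection minimizing $\sum_j(i(j)-j)^2$, and this sum depends only on the monomial. Hence no other bijection contributes, and the coefficient is $\pm1$.
\end{proof}

\section{A leading term formula}

In this section we assume that the $p$-part of the group $\mu(L)$ of roots of unity in $L$ is $\mu_p$. We combine Proposition \ref{prop:Eis} and Theorem \ref{thm:euler} to find the exact order of vanishing of a family of twists modulo $\frmm$.

Let $P$ be a finite abelian $p$-group and $\pi\colon L_S^\times\to P$ a continuous homomorphism which is trivial on $E$. For a test function $f$ supported on $y\in L_S^\times$ put
\[
\theta(f)=\sum_{g\in P}I\bigl(f\cdot1_{\pi(y)=g^{-1}}\bigr)[g]\in\OO[P].
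\]
Let $s=|S|$ and $N>s$. Let $\Psi\colon\OO[P]\to k[T]/T^N$ be a homomorphism of $\OO$-algebras, and define $\ell_w\in\Hom(L_w^\times,k)$ by
\[
\Psi(\pi(y))\equiv1+T\sum_{w\in S}\ell_w(y_w)\pmod{T^2}.
\]
Let $(k^S)^0$ be the space of vectors with sum zero. We define the \emph{regulator map}
\begin{equation}\label{eq:reg}
\reg_{S,\ell}\colon E\otimes k\to(\ol U\otimes k)\oplus(k^S)^0,\qquad u\mapsto\bigl(u,(\ell_w(u))_w\bigr).
\end{equation}
Its source has dimension $d+s$ and its target has dimension $d+s-1$. Let $G_L$ be the absolute Galois group of $L$. After fixing a generator $\zeta_p$ of $\mu_p$, Kummer theory gives an injection $b\mapsto\kappa_b$ of $E\otimes k$ into $\Hom(G_L,k)$.

\begin{theorem}\label{thm:leading}
Suppose that $\reg_{S,\ell}$ is surjective. Then the prime $\frc$ can be chosen with the following property. If $f=f'(t,y)h_0(c)$ is a test function supported on $y\in\cD$, and $f'\equiv1_\cD(y)\pmod\frmm$, then $\Psi(\theta(f))$ is $T^{s-1}$ times a unit.
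\end{theorem}

\begin{proof}
\emph{Step 1: the choice of $\frc$.}
Let $b$ span the kernel of \eqref{eq:reg}. A group is not the union of two proper subgroups. By Chebotarev's theorem there is thus a prime $\frc\notin S\cup\Sigma_p$ with $\kappa_b(\Fr_\frc)\ne0$ and $\kappa_{\zeta_p}(\Fr_\frc)\ne0$.

The second condition says that $\mu_p$ is the $p$-part of $(O_L/\frc)^\times$. So we can write $E=\mu(L)\times E'$, where the elements of $E'$ are $p$-th powers modulo $\frc$. The first condition then says that \eqref{eq:reg} is bijective on $E'\otimes k$. Put $\Gamma=E'\cap O_L^\times$.

Let $Q\subset C\smallsetminus0$ be an orbit of the $p$-th powers in $(O_L/\frc)^\times$, and put
\[
h_1=\tfrac{N\frc-1}{p}\,1_{\{0\}}-1_Q\in R[C]^0 .
\]
Then $h_1$ is $E'$-invariant, $h_1(0)$ is a unit, and $h_0=\sum_{\zeta\in\mu_p}\zeta h_1$. For every test function $gh_0$ it follows that
\[
I(gh_0)=\frac{p}{|\mu(L)|}\,\langle gh_1\rangle_\Gamma ,
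\]
and the factor in front is a unit.

Let $B=k[T]/T^s$. Inserting $h_1$ into $\Eis$ and taking the total mass, we get an $E'$-equivariant morphism
\[
\ol\Eis\colon C_c(L_S\smallsetminus0,B)\to B[d-1],\qquad \ol\Eis\circ\partial=\pm h_1(0)\,\ol\eu .
\]
Put $\xi=\prod_w\xi_w=(\Psi\circ\pi)^{-1}$. The image of $\Psi(\theta(f))$ in $B$ is a unit times $\ol\Eis(\xi1_\cD)\cap[\Gamma]$.

\smallskip
\noindent\emph{Step 2: passage to $E'$.}
Let $a\in L_w^\times$ act on $B$-valued functions on $L_w^\times$ by $(a*g)(y)=\xi_w(a)g(a^{-1}y)$. Since $\xi$ is trivial on $E$, the resulting action of $E$ on functions on $L_S^\times$ is the usual one. Consider the cocycle
\[
\mathbf z_w(a)=a*(\xi_w1_{O_w})-\xi_w1_{O_w}=\xi_w\cdot(1_{aO_w}-1_{O_w})\in C_c(L_w^\times,B).
\]
Number the primes of $S$ from $1$ to $s$, and identify $L_S^\times/O_S^\times$ with $\Z^s$. The class $\mathbf z_1\cup\dots\cup\mathbf z_s$ is $\xi$ times the inflation of a generator of $H^s(\Z^s,\Z[\Z^s])$. The cap product of this generator with the fundamental class of $E'/\Gamma\subset\Z^s$ is the class of $\pm1_\cD$. Hence
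\begin{equation}\label{eq:cup}
\ol\Eis(\xi1_\cD)\cap[\Gamma]=\pm\,\ol\Eis(\mathbf z_1\cup\dots\cup\mathbf z_s)\cap[E'].
\end{equation}

\smallskip
\noindent\emph{Step 3: division by $T$.}
The function $g_w=(\xi_w-1)/T$ is well defined with values in $B$. Let $\mathbf c_w$ be the coboundary of $g_w1_{O_w}$. Near $0$ the function $\mathbf c_w(a)$ has the constant value $-g_w(a)$. So $\mathbf c_w$ is a cocycle with values in $C_c(L_w,B)$, and $\mathbf c_w(a)(0)\equiv\ell_w(a)\pmod T$.

The difference $\mathbf z_w-T\mathbf c_w$ is the coboundary of $1_{O_w}\in C_c(L_w,B)$. The values of $\mathbf z_1$ vanish near $0$. In $H^s(E',C_c(L_S\smallsetminus0,B))$ we therefore have
\[
\mathbf z_1\cup\dots\cup\mathbf z_s=T^{s-1}\,\mathbf z_1\cup\mathbf c_2\cup\dots\cup\mathbf c_s .
\]
Modulo $T$, the last cup product is the coboundary of $1_{O_1}\otimes(\mathbf c_2\cup\dots\cup\mathbf c_s)$. This cochain has values in $C_c(L_S,k)$, and its value at the origin is $\ell_2\cup\dots\cup\ell_s$. So the cup product represents $\partial(\ell_2\cup\dots\cup\ell_s)$, and \eqref{eq:cup} equals
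\[
\pm h_1(0)\,T^{s-1}\,(\ol\eu\cup\ell_2\cup\dots\cup\ell_s)\cap[E'].
\]
By Theorem \ref{thm:euler} the last factor is a non-zero multiple of the determinant of \eqref{eq:reg} on $E'\otimes k$. This is non-zero by Step 1.
\end{proof}

\section{Auxiliary primes}

In this section we assume (T). We show that the regulator map over an abelian extension of $L$ can be made surjective by characters which come from $L$.

\subsection{Admissible pairs}
Let $F/L$ be an abelian extension containing $\mu_p$ whose Galois group $H$ has order prime to $p$. Fix a finite set $S_0$ of at least four primes of $L$ which contains $\ol\Sigma_p$, is disjoint from $\Sigma_p$, and is such that the $S_0$-class groups of $L$ and $F$ are trivial. Let $n\ge3$ and $F_n=F(\mu_{p^n})$. By (T),
\begin{equation}\label{eq:totram}
\text{$F_n/F$ is totally ramified at a prime above $\Sigma_p$ and at a prime above $\ol\Sigma_p$.}
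\end{equation}
Moreover the $p$-part of $\mu(F)$ is $\mu_p$.

Let $S\supset S_0$ be finite and disjoint from $\Sigma_p$. Let $V_S\subset\Hom(G_L,k)$ be spanned by the reductions of those characters $G_L\to\Z/p^n$ which are unramified outside $S\smallsetminus S_0$. We identify characters of Galois groups with characters of idele class groups. We call a pair $(S,\ell)$ with $\ell\in V_S$ \emph{admissible} if $\ell_w\ne0$ for all $w\in S\cup\Sigma_p$ and $\ell$ takes more than $8$ values.

Let $S_F$ be the set of primes of $F$ above $S$. In this section $E$, $U$ and $\reg_{S,\ell}$ refer to the field $F$, the set $S_F$ and the restriction of $\ell$ to $G_F$. As $p\nmid|H|$, the local components of an admissible $\ell$ at $S\cup\Sigma_p$ remain non-zero over $F$.

\begin{proposition}\label{prop:primes}
There is a constant $s_0$, independent of $n$, with the following property. There is an admissible pair $(S,\ell)$ with $|S|\le s_0$ such that $\reg_{S,\ell}$ is surjective, and $S\smallsetminus S_0$ can be chosen to avoid any given finite set.
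\end{proposition}

This follows from the next two lemmas. The first gives a pair whose cokernel has dimension bounded independently of $n$, and the second lowers that dimension. All new primes come from Chebotarev's theorem, so they can avoid any finite set.

Fix an isomorphism $\mu_{p^n}\cong\Z/p^n$. Let $\frq$ be a prime which splits completely in $L(\mu_{p^n})$. The choice of a prime of $\ol\Q$ above $\frq$ turns the $p^n$-th power residue symbol into a surjection $\log_\frq\colon O_\frq^\times\to\Z/p^n$. On global elements it is the Kummer pairing with the Frobenius.

\begin{lemma}
There is an admissible pair with $|S|<2|S_0|+|\Sigma_p|$.
\end{lemma}

\begin{proof}
Let $S^+=S_0\cup\Sigma_p$. Consider the lattice of all $(m_w)\in\Z^{S^+}$ with $\sum_wm_w\ord_w(p)=0$. By (T), its span in $k^{S^+}$ lies in no coordinate hyperplane.

The kernel of $L^\times/p^n\to L(\mu_{p^n})^\times/p^n$ is $H^1(\Gal(L(\mu_{p^n})/L),\mu_{p^n})$, which vanishes for odd $p$. For $p=2$ the Galois group is $(\Z/2^n)^\times$ by (T), so the kernel has order two \cite[\S IX.1]{NSW}. It is then generated by $2^{2^{n-1}}$.

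In both cases a lattice vector gives a homomorphism $\sum_wm_w\ord_w$ to $\Z/p^n$ which is trivial on this kernel. By Kummer theory and Chebotarev's theorem, it agrees on the $S^+$-units of $L$ with $\log_\frq$ for infinitely many $\frq$. Since the $S^+$-class group is trivial, $\sum_wm_w\ord_w-\log_\frq$ defines a character $G_L\to\Z/p^n$ which is ramified only at $\frq$.

Do this with distinct primes $\frq$ for a basis of the lattice, which has at least four elements, and add these primes to $S_0$. A general $k$-linear combination of the resulting characters is admissible.
\end{proof}

\subsection{Lowering the corank}

\begin{lemma}
Let $(S,\ell)$ be admissible and suppose that $\reg_{S,\ell}$ is not surjective. Then there is an admissible pair $(S',\ell')$ with $|S'|=|S|+3$ whose regulator map has a smaller cokernel.
\end{lemma}

\begin{proof}
\emph{Step 1: two characters.}
The map $\reg_{S,\ell}$ is $H$-equivariant, and $k[H]$ is semisimple. By the unit theorem,
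\[
E\otimes k\cong(\mu_p\otimes k)\oplus k[H]^d\oplus(k^{S_F})^0 .
\]
By the logarithm, $U/U^p$ is isomorphic to the sum of $\F_p[H]^d$ and $\bigoplus_{w\mid\Sigma_p}\mu_p$. The second summand is isomorphic to the module of unramified Kummer classes, so $\ol U\cong\F_p[H]^d$. Consequently
\[
\ker(\reg_{S,\ell})\cong\mathrm{coker}(\reg_{S,\ell})\oplus(\mu_p\otimes k).
\]

Let $\eta$ be a character of $H$ occurring in the cokernel. The elements $b$ with $\kappa_b\in k\ell$ form a space of dimension at most one, on which $H$ acts as it does on $\mu_p$. So we can choose $b$ in the $\eta$-part of the kernel with $\kappa_b\notin k\ell$. As $b$ dies in $\ol U\otimes k$, the character $\kappa_b$ is unramified above $\Sigma_p$.

Next, represent a non-zero linear form on the $\eta$-part of the cokernel by an eigenvector $(a_U,(c_w))\in\Hom(\ol U,k)\oplus k^{S_F}$. The homomorphism $a_U+\sum_wc_w\ell_w$ vanishes on $E$, so it defines a character $a\colon G_F\to k$. On ideles it satisfies $a(hx)=\eta(h)a(x)$. It is unramified above $\ol\Sigma_p$, because $\ell$ is. Since all $\ell_w$ are non-zero, $a\notin k\ell$.

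Put $G=G_{F_n}$. The character $\ell$ is unramified above $p$. By \eqref{eq:totram}, each of the pairs $(a,\ell)$ and $(\kappa_b,\ell)$ remains linearly independent on $G$, and $\ell(G)=\ell(G_L)$.

\smallskip
\noindent\emph{Step 2: three primes.}
Choose $\tau_1\in G$ with $\ell(\tau_1)\neq0$, and put
\[
a'=\ell(\tau_1)a-a(\tau_1)\ell,\qquad \kappa'=\ell(\tau_1)\kappa_b-\kappa_b(\tau_1)\ell .
\]
The kernels of $a'$ and $\kappa'$ are proper subgroups of $G$, so their union has Haar measure at most $3/4$. The set on which $\ell$ takes one of the values $0$ and $-\ell(\tau_1)$ has measure less than $1/4$. Choose $\tau_2$ outside these sets and put $\tau_3=\tau_1\tau_2$. Then $\ell(\tau_i)\ne0$ for $i=1,2,3$, and the function $\Xi=a\kappa_b/\ell$ satisfies
\begin{equation}\label{eq:three}
\Xi(\tau_1)+\Xi(\tau_2)-\Xi(\tau_3)=\frac{a'(\tau_2)\,\kappa'(\tau_2)}{\ell(\tau_1)\ell(\tau_2)\ell(\tau_3)}\ne0 .
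\end{equation}

Take a finite Galois extension of $L$ which contains $F_n(E^{1/p^n})$ and through which $a$ and $\ell$ factor. Choose distinct new primes $\frq_1,\frq_2,\frq_3$ of $L$, and primes above them, with Frobenius elements $\tau_1,\tau_2,\tau_3$ in this extension. They split completely in $F_n$.

Since $\tau_3=\tau_1\tau_2$, the homomorphism $\log_{\frq_1}+\log_{\frq_2}-\log_{\frq_3}$ kills the $S$-units of $L$. It therefore defines a character $G_L\to\Z/p^n$ which is ramified only at the $\frq_i$ and is locally trivial at every prime of $S$. Put $S'=S\cup\{\frq_1,\frq_2,\frq_3\}$, and let $\ell^*\in V_{S'}$ be the reduction of this character.

\smallskip
\noindent\emph{Step 3: perturbation.}
For $x\in k$ write $\reg_{S',\ell+x\ell^*}=A_0+xA_1$. The components of $A_0$ at the new primes $w$ of $F$ are $\ell(\Fr_w)\ord_w$, with $\ell(\Fr_w)\ne0$. So $A_0$ has the same kernel as $\reg_{S,\ell}$, and a cokernel of the same dimension.

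Extend $(a_U,(c_w))$ to a linear form $\widetilde a$ on the new target by putting $c_w=a(\Fr_w)/\ell(\Fr_w)$ at the new primes. The reciprocity law for $a$ gives $\widetilde aA_0=0$, and we also have $A_0b=0$. The product $c_w\ell^*_w(b)$ does not change when $w$ is replaced by an $H$-conjugate. Hence by \eqref{eq:three}
\[
\widetilde aA_1b=\sum_{w\ \mathrm{new}}c_w\ell^*_w(b)=|H|\bigl(\Xi(\tau_1)+\Xi(\tau_2)-\Xi(\tau_3)\bigr)\ne0 .
\]
It follows that $A_0+xA_1$ has larger rank than $A_0$ for all but finitely many $x$. The pair $(S',\ell+x\ell^*)$ is also admissible for all but finitely many $x$. As $k$ is infinite, the lemma follows.
\end{proof}

\section{Application to critical values}

In this section we prove the results stated in the introduction.

\subsection{The upper bound}
We first pass from a non-zero coefficient modulo $\frmm$ to a character value of small valuation. Let $P=(\Z/p^n)^r$, with standard generators $Z_1,\dots,Z_r$ written multiplicatively. Then $k[P]=k[T_1,\dots,T_r]/(T_i^{p^n})$ with $T_i=Z_i-1$.

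\begin{lemma}\label{lem:newton}
Let $\lambda<p^n$. Suppose that the reduction of $\Theta\in\OO[P]$ contains a monomial in the $T_i$ of degree at most $\lambda$. Then some character $\psi$ of $P$ satisfies
\[
v(\psi(\Theta))\le\frac{\lambda^2}{(p-1)p^{n-1}}.
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $p^n$-th root of unity and write
\[
\Theta=\sum_{0\le J_i<p^n}c_J\prod_i\prod_{0\le j<J_i}(Z_i-\zeta^j),\qquad c_J\in\OO .
\]
By assumption $c_J$ is a unit for some $J$ with $|J|\le\lambda$. By Newton's formula for divided differences, $c_J$ is a sum of character values of $\Theta$, each divided by a product of $|J|$ factors $\zeta^j-\zeta^{j'}$ with $0<|j-j'|\le\lambda$. Each factor has valuation at most $\lambda/((p-1)p^{n-1})$.
\end{proof}

\begin{theorem}[Optimal integrality]\label{thm:main}
Let $\Sigma$ be ordinary at $v$, assume \textup{(T)}, and let $\chi$ be critical of type $\Sigma$ and conductor $\frf$. There is a constant $C_\chi$ such that for every large $n$ there are infinitely many characters $\psi$ with $\psi^{p^n}=1$, of non-trivial conductor prime to $p\frf$, such that
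\[
0\le v(\cL_\frc(\chi\psi))-v(\varepsilon_\Sigma(\chi))\le C_\chi\,p^{-n}
\]
for some prime $\frc\nmid p$ at which $\chi\psi$ is unramified.
\end{theorem}

\begin{proof}
\emph{Step 1: the set-up.}
Choose a character $\chi_1$ of infinity type $-\one$ which is unramified at $p$. Let $F$ be the compositum of $L(\mu_p)$ and the extensions cut out by the reductions of $\widehat\chi$ and $\widehat\chi_1$ modulo $\frmm$. Then $H=\Gal(F/L)$ is abelian of order prime to $p$. A subscript $F$ on a character denotes composition with the norm, so that
\begin{equation}\label{eq:trivial}
\widehat\chi_F\equiv\widehat\chi_{1,F}\equiv1\pmod\frmm .
\end{equation}
Choose $S_0$ so that $\chi$ and $\chi_1$ are unramified outside $S_0\cup\Sigma_p$, and let $(S,\ell)$ be given by Proposition \ref{prop:primes}.

Write $\ell=\sum_{i=1}^rx_i\ell_i$, with $x_i\in k$ and with characters $\ell_i\colon G_L\to\Z/p^n$ unramified outside $S\smallsetminus S_0$. Put $\pi=(\ell_i)\colon G_L\to P=(\Z/p^n)^r$, and define
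\[
\Psi\colon\OO[P]\to k[T]/T^{p^n},\qquad T_i\mapsto x_iT .
\]
Then $\Psi\circ\pi\equiv1+T\ell\pmod{T^2}$. Consequently, if $\ell(g)\neq0$ and $u\in\OO$, the element $\Psi(u[\pi(g)]-1)$ has $T$-adic order at most one.

\smallskip
\noindent\emph{Step 2: non-vanishing over $F$.}
We apply Sections 2 and 4 to $F$, to $S_1=S=S_F$, and to the restriction of $\pi$. Let $\mathfrak C$ be the prime of $F$ given by Theorem \ref{thm:leading}, and put
\[
\theta_1=\theta(f_{\chi_{1,F}}),\qquad\theta_1^*=\theta(f^*_{\chi_{1,F}}),\qquad\theta^*=\theta(f^*_{\chi_F}).
\]
We view a character $\psi$ of $P$ as a Hecke character of $L$ through $\pi$. Applying $\psi$ to one of these three elements twists the character in the test function by $\psi_F$.

Since $\chi_1$ has $\alpha=\one$ and is unramified at $p$, we have $f_{\chi_{1,F}}=\widehat\chi_{1,F}(y)^{-1}1_\cD(y)h_0$. By \eqref{eq:trivial} and Theorem \ref{thm:leading}, $\Psi(\theta_1)$ has order $|S_F|-1$. Theorem \ref{thm:lower}, applied to all twists, gives
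\[
\theta_1^*=\theta_1\prod_{w\mid\Sigma_p}\bigl(1-\chi_{1,F}(w)^{-1}Nw^{-1}[\pi(\Fr_w)]^{-1}\bigr).
\]
By admissibility, the image under $\Psi$ of each factor in the product has order at most one. Finally \eqref{eq:fstar}, \eqref{eq:trivial} and Lemma \ref{lem:integral} show that $\theta^*\equiv\theta_1^*\pmod\frmm$.

Choose a prime $\frc\notin S\cup\Sigma_p$ of $L$ with $\ell(\Fr_\frc)\ne0$, let $g=\pi(\Fr_\frc)$, and put
\[
\Theta=\theta^*\cdot([g]-1)\prod_{\eta}\bigl((\chi\eta)(\frc)N\frc\,[g]-1\bigr),
\]
where $\eta$ runs over the complex characters of $H$. The orders of the factors of $\Psi(\Theta)$ add up to at most
\[
\lambda=|H|\,(s_0+|\Sigma_p|+1),
\]
which is independent of $n$. For $p^n>\lambda$, Lemma \ref{lem:newton} gives a character $\psi$ with
\begin{equation}\label{eq:small}
v(\psi(\Theta))\le2\lambda^2p^{-n}.
\end{equation}

\smallskip
\noindent\emph{Step 3: descent to $L$.}
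The $L$-function of $(\chi\psi)_F$ is the product of those of the $\chi\eta\psi$, prime by prime. The corresponding identity holds for the factors $\cE$, for the factorials and for the periods. It holds for $\varepsilon_\Sigma$ up to a fourth root of unity, by the inductivity of local constants \cite[\S3]{Tate}. Theorem \ref{thm:lower} over $F$ therefore gives
\[
\psi(\Theta)\sim(\psi(\frc)-1)\,\bigl((\chi\psi)_F(\mathfrak C)N\mathfrak C-1\bigr)
\prod_\eta\cE(\chi\eta\psi)\cdot\frac{\cL_{\frc,S}(\chi\eta\psi)}{\varepsilon_\Sigma(\chi\eta\psi)} .
\]
By Theorem \ref{thm:lower} over $L$, every factor on the right lies in $\OO$. So each of them satisfies the bound \eqref{eq:small}.

The bound for $\psi(\frc)-1$ shows that, for large $n$, the order of $\psi$ exceeds the class number of $L$. Hence $\psi$ is ramified, and its conductor is supported on $S\smallsetminus S_0$.

Now take $\eta=1$. We have $\varepsilon_\Sigma(\chi\psi)\sim\varepsilon_\Sigma(\chi)$, since $\psi$ has finite order and is unramified at $p$. Moreover $\cL_{\frc,S}(\chi\psi)$ is a multiple of $\cL_\frc(\chi\psi)$ by an element of $\OO$. This gives the upper bound with $C_\chi=2\lambda^2$. The lower bound is Theorem \ref{thm:lower}. As $S\smallsetminus S_0$ can avoid any finite set, we obtain infinitely many $\psi$.
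\end{proof}

\subsection{Partial values and non-ordinary places}\label{sec:nonord}
We now assume that $p\nmid d_L$ and allow $\Sigma$ to be non-ordinary. As in \cite{KS}, the periods are formed with integral bases at $v$. For a critical infinity type $\mu$ attached to $\Sigma$, let $m_v(\mu)$ be the infimum of $v(\cL_\frc(\chi))$ over all $\chi$ of infinity type $\mu$ and conductor $\frf\neq(1)$ prime to $p$, and over all $\frc\nmid p\frf$. The theorem of Kings and Sprang says that $m_v(\mu)\ge0$.

\begin{corollary}\label{cor:dichotomy}
Let $p\nmid d_L$.
\begin{enumerate}
\item If $\Sigma$ is ordinary at $v$, then $m_v(\mu)=0$ for all $\mu$. Moreover, for each $\mu$ there are $\chi$ and $\frc$ as above and a ray class $[\mathfrak b]$ such that
\[
\frac{(\alpha-\one)!\,(2\pi i)^{|\beta|}}{\Omega^\alpha\Omega^{\vee\beta}}
\bigl(\chi(\frc)N\frc\,L_\frf(\chi,0,[\mathfrak b])-L_\frf(\chi,0,[\mathfrak b\frc])\bigr)
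\]
is a unit at $v$.
\item If $\Sigma$ is not ordinary at $v$, there is a constant $c>0$ such that $m_v(-j\one)\ge c\lfloor(j-1)/p\rfloor$ for all $j\ge1$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\varpi_R$ be a uniformizer of $R$. We may assume that the integral bases are defined over $R$. All torsion points of order prime to $p$ are defined over $R$ as well.

(1) Condition (T) holds, and $\varepsilon_\Sigma(\chi)=1$ if $\chi$ is unramified at $p$. So $m_v(\mu)=0$ by Theorem \ref{thm:main}. Take $\mathfrak b$ prime to $p\frf\frc$. By \cite[Theorem 4.9 and the proof of Corollary 4.13]{KS}, the displayed number is the unit $\chi(\mathfrak b\frc)$ times an element of $R$. The sum of these numbers over all $[\mathfrak b]$ is $\cL_\frc(\chi)$. Hence one of them is a unit as soon as $v(\cL_\frc(\chi))<v(\varpi_R)$.

(2) The mechanism is that of Katz's supersingular divisibilities \cite{Katz81}. Identify the embeddings of $L$ with the homomorphisms $O_L\to k$. As $\Sigma$ is not ordinary, there is a $\sigma\in\Sigma$ with $\sigma^p\notin\Sigma$. On the special fibre $\partial_\sigma^p$ is an invariant derivation on which $O_L$ acts through $\sigma^p$, so it vanishes. Therefore the differential operator $\partial^{(j-1)\one}$ on $\cA$ is divisible by $\varpi_R^{\lfloor(j-1)/p\rfloor}$. The same holds on $\mathfrak a\otimes\cA$ for $\mathfrak a$ prime to $p$.

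For $\beta=0$, the proofs of \cite[Theorems 4.9 and 4.10]{KS} write $\cL_\frc(\chi)$ as an $\OO$-linear combination of specializations of this operator, applied to integral classes with coefficients in $\Omega^d$. The claim follows with $c=v(\varpi_R)$.
\end{proof}

\end{document}
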